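# Twisted sums of three squares and of three triangular numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using rational rotations and approximate groups, we study the representations of $N$ by three squares, twisted by an arbitrary character of $\mathbb Z^3$. For all large $N\not\equiv0,4,7\pmod 8$ we bound the high moments of the twisted sum with an asymptotically optimal exponent. If $N$ has a square divisor $k^2$ with $N^\eta\le k\le N^{1/2-\eta}$, we save a power of $N$ at every frequency outside the major arcs. For such $N=8n+3$, a positive proportion of the binary digits of all three variables in $n=t_x+t_y+t_z$ can be prescribed.

## 1. Introduction

Gauss showed that every $n\in\mathbb N=\{0,1,2,\ldots\}$ is a sum of three triangular numbers $t_x=x(x+1)/2$. The mixed sums $x^2+t_y+t_z$ and $x^2+y^2+t_z$ also take every value in $\mathbb N$. All three statements concern lattice points on a sphere, because
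$$\begin{aligned}
8(t_x+t_y+t_z)+3&=(2x+1)^2+(2y+1)^2+(2z+1)^2,\\
4(x^2+t_y+t_z)+1&=(2x)^2+(y+z+1)^2+(y-z)^2,\\
8(x^2+y^2+t_z)+1&=(2x+2y)^2+(2x-2y)^2+(2z+1)^2.
\end{aligned}$$

Z.-W. Sun [S] counted the solutions of $x^2+t_y+t_z=n$ with the sign $(-1)^x$, and found that the result is zero unless $n=2t_m$. This allowed him to prescribe the parity of $x$. His first two conjectures were settled in [OS] and [GPS]. To impose finer conditions on the variables, one needs cancellation when $(-1)^x$ is replaced by an arbitrary character of $\mathbb Z^3$. That is the subject of this paper.

Call a positive integer $N$ *admissible* if $N\not\equiv0,4,7\pmod8$. Put $e(t)=e^{2\pi it}$ and
$$R=\sqrt N,\qquad S_N=\{v\in\mathbb Z^3:|v|^2=N\},\qquad \widehat S_N(\alpha)=\sum_{v\in S_N}e(\alpha\cdot v).$$
By the theorems of Gauss and Siegel,
$$|S_N|=R^{1+o(1)}\quad\text{for admissible }N.\tag1$$
We write $\|\alpha\|$ for the distance from $\alpha\in\mathbb R^3$ to $\mathbb Z^3$ in the maximum norm, and use this metric on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. The *major arcs* are
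$$\mathfrak M(\varepsilon)=\{\alpha:\ \|q\alpha\|\le R^{\varepsilon-1}\text{ for some integer }1\le q\le R^\varepsilon\}.$$

The basic distribution result is due to W. Duke [D]; see also [DS].

**Theorem A.** *As $N\to\infty$ through admissible squarefree integers, the points $v/R$ with $v\in S_N$ become equidistributed on the unit sphere.*

The modular forms behind Theorem A apply when $\alpha$ is very close to a rational point with small denominator. For general $\alpha$ and $d\ge4$ squares, Kloosterman's method gives an error $O(N^{(d-1)/4+\varepsilon})$ (A. Magyar [Ma]). For $d=3$ this exponent is the trivial one.

The moments are also poorly understood. For $a:S_N\to\mathbb C$ put
$$F(\alpha)=\sum_{v\in S_N}a(v)e(\alpha\cdot v).$$
J. Bourgain [B1] conjectured that $\|F\|_p\ll R^{1/2-3/p+\varepsilon}\|F\|_2$ for $p\ge6$. The classical fourth moment gives this with $2/p$ in place of $3/p$. The best published improvements known to us use incidence geometry [BM, Mu], and their numerator stays below $5/2$.

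We shall use one very recent theorem. It appears in the preprint [O]; see also [J].

**Theorem B.** *No Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$.*

Our first result holds for every large admissible $N$.

**Theorem 1.** *Let $\varepsilon>0$. There are a positive integer $s$ and a number $\delta>0$ such that the following hold for all sufficiently large admissible $N$.*

(i) *Every $w\in\mathbb Z^3$ has at most $|S_N|^sR^{-3+\varepsilon}$ representations $w=v_1+\cdots+v_s$ with $v_i\in S_N$.*

(ii) *For all coefficients $a(v)$ and all $p\ge2s$,*
$$\|F\|_p\le|S_N|^{1/2}R^{-(3-\varepsilon)/p}\|F\|_2 .$$

(iii) *If $|a(v)|\le1$ for all $v$, then the set $\{\alpha\in\mathbb T^3:|F(\alpha)|\ge R^{1-\delta}\}$ can be covered by at most $R^\varepsilon$ balls of radius $1/R$.*

*Remark.* The number $3$ in (i) is best possible, since the sums lie in a ball containing $O_s(R^3)$ lattice points.

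When $N$ has a square divisor of intermediate size, we can locate the exceptional frequencies.

**Theorem 2.** *Let $\varepsilon>0$ and $0<\eta<1/2$. There is $\delta>0$ with the following property. Let $N$ be sufficiently large and admissible, and suppose that*
$$k^2\mid N\quad\text{for some integer }k\text{ with }R^\eta\le k\le R^{1-\eta}.\tag2$$
*Then for every product of intervals $\mathcal B\subset\mathbb R^3$ and every $\alpha\notin\mathfrak M(\varepsilon)$,*
$$\Big|\sum_{v\in S_N\cap\mathcal B}e(\alpha\cdot v)\Big|\le R^{1-\delta}.$$

A power saving lets us confine all three variables to sets whose density is a negative power of $n$.

**Theorem 3.** *Let $0<\eta<1/2$. There is $c>0$ with the following property. Suppose that $N=8n+3$ is large and satisfies (2). Let $\mathcal T_n$ be the set of $(x,y,z)\in\mathbb N^3$ with $t_x+t_y+t_z=n$, and put $m=\lfloor\log_2R\rfloor$.*

(i) *Prescribe a total of $u\le cm$ binary digits of $x$, $y$ and $z$, at arbitrary positions between $\eta m$ and $(1-\eta)m$. Then*
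$$(1+O(R^{-c}))\,2^{-u}|\mathcal T_n|$$
*elements of $\mathcal T_n$ have these digits.*

(ii) *If $\theta_1,\theta_2,\theta_3$ are fixed real algebraic irrationals, then the points $(\theta_1x,\theta_2y,\theta_3z)\in\mathbb T^3$ with $(x,y,z)\in\mathcal T_n$ have discrepancy $O(R^{-c})$.*

*Remark.* Every large integer $n$ is within $O(n^\eta)$ of an integer to which Theorem 3 applies. To see this, take an odd $k$ between $2R^\eta$ and $3R^\eta$, and solve $8(n-r)+3\equiv0\pmod{k^2}$ with $0\le r<k^2$. We have not been able to remove the hypothesis (2).

The rotations we use are those of Venkov and Linnik [L]. The passage from large moments to approximate groups follows Bourgain–Glibichuk–Konyagin [BGK] and Bourgain–Gamburd [BG]. The idea of producing many large Fourier coefficients from a single one occurs in [BGK] and [BFLM]. The main point here is Lemma 3: an approximate group containing many points of $S_N$ must contain much of the axis of each of two rotations, and so must be nearly everything.

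Section 2 contains the proof of Theorem 1, and Section 3 those of Theorems 2 and 3. Section 4 describes what remains open.

## 2. Proof of Theorem 1

Throughout, $N$ is large in terms of all fixed parameters.

**Lemma 1.** *If $u\in\mathbb Z^3$, $0<|u|\le R$ and $t\in\mathbb Z$, then at most $R^{o(1)}$ points $v\in S_N$ satisfy $u\cdot v=t$.*

*Proof.* Choose a nonzero integer vector $u'\perp u$ with $|u'|\le|u|$, and put $u''=u\times u'$. The point $v$ is determined by $X=u''\cdot v$ and $Y=u'\cdot v$, and
$$X^2+|u|^2Y^2=|u'|^2(N|u|^2-t^2).$$
An imaginary quadratic field has $O(M^\varepsilon)$ integers of norm $M\ge1$, uniformly in the field. The lemma follows. ∎

Let $\mathcal O$ be the ring of Hurwitz quaternions, with norm $\operatorname{nr}x=x\bar x$. Its one-sided ideals are principal, and we identify its pure elements with $\mathbb Z^3$. For $x\in\mathcal O$, the map $v\mapsto xv\bar x$ is given by an integer matrix $A_x$. If $x$ is not real, then $v\mapsto xvx^{-1}$ is a nontrivial rotation whose axis is spanned by the pure part of $x$.

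**Lemma 2.** *Fix $0<\tau\le1/100$ and put $P=R^{4\tau}$. Let $S'\subset S_N$ with $|S'|\ge R^{1-\tau}$. Then there are $y_1,y_2\in\mathcal O$ of norm at most $P^2$, with linearly independent pure parts, such that*
$$|\{v\in S':y_ivy_i^{-1}\in S'\}|\ge R^{1-18\tau}\qquad(i=1,2).$$

*Proof.* Let $\mathcal P$ be the set of odd primes $p\le P$ with $\left(\frac{-N}p\right)=1$. The character $\chi=\left(\frac{-4N}{\cdot}\right)$ is nonprincipal. Theorem B and the explicit formula give
$$\sum_{p\le P}\chi(p)\log p\ll P^{7/8}\log^2N,$$
and therefore
$$|\mathcal P|\ge R^{3\tau}.\tag3$$

Delete from $S'$ the $O(P^3)$ points that are parallel to a nonzero integer vector of length at most $2P$. At least half of $S'$ remains, and we keep the name $S'$ for it.

Let $v\in S'$ and $p\in\mathcal P$. Choose $t\in\mathbb Z$ with $p\mid t^2+N$, and write $\mathcal Op+\mathcal O(t+v)=\mathcal Ox$. Since $p\mid\operatorname{nr}(t+v)$ and $t+v\notin p\mathcal O$, we have $\operatorname{nr}x=p$. If $t+v=zx$, then $xvx^{-1}=xz-t\in\mathcal O$. We fix one such $x=x(v,p)$ and obtain a point
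$$\phi(v,p)=xvx^{-1}\in S_N.$$

For fixed $v\in S'$, the points $\phi(v,p)$ are distinct. Indeed, suppose that $\phi(v,p)=\phi(v,p')$ with $p\ne p'$. Then $\overline{x(v,p')}\,x(v,p)$ commutes with $v$, and it is not real because its norm is $pp'$. Twice its pure part is an integer vector of length at most $2P$ parallel to $v$, which we have excluded.

Let $W$ be the number of quadruples $(v,p,v',p')$ with $\phi(v,p)=\phi(v',p')$. By Cauchy's inequality and (3),
$$W\ge\frac{|S'|^2|\mathcal P|^2}{|S_N|}\ge|S'||\mathcal P|R^{2\tau-o(1)}.$$
For each quadruple put $y=\overline{x(v',p')}\,x(v,p)$. Then $\operatorname{nr}y=pp'$ and $v'=yvy^{-1}$.

Fix $u\in\mathbb Z^3$ with $0<|u|\le2P$. If $y\in\mathbb Q+\mathbb Qu$, then $u\cdot v'=u\cdot v$. Given $(v,p)$, Lemma 1 leaves $R^{o(1)}$ choices for $v'$, and the distinctness just proved leaves at most one for $p'$. Hence at least $W/2$ quadruples have $y\notin\mathbb Q+\mathbb Qu$.

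There are $O(P^4)$ possible values of $y$, and a pair $(y,v)$ arises from at most two quadruples. So some $y\notin\mathbb Q+\mathbb Qu$ satisfies $yvy^{-1}\in S'$ for $\gg W/P^4$ points $v\in S'$, and this number exceeds $R^{1-18\tau}$. Taking $u=(1,0,0)$ gives $y_1$. Taking $u$ to be twice the pure part of $y_1$ then gives $y_2$. ∎

Fix a prime $\ell$ with $2R<\ell\le4R$, and regard $S_N$ as a subset of $G=\mathbb F_\ell^3$. For $B\subset G$, let $jB$ denote the $j$-fold sumset. We call $B$ a *$K$-approximate group* if $0\in B=-B$ and $2B$ is covered by at most $K$ translates of $B$. In that case $jB$ is covered by at most $K^{j-1}$ translates of $B$.

If $B$ and $B'$ are $K$-approximate groups, then $2B\cap2B'$ is a $K^6$-approximate group. Indeed, $4B\cap4B'$ is covered by at most $K^6$ sets $(x+B)\cap(x'+B')$, and each of these lies in a translate of $2B\cap2B'$.

Say that $B$ is *$\tau$-rich* if it is an $R^\tau$-approximate group and some translate of it contains at least $R^{1-\tau}$ points of $S_N$.

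**Lemma 3.** *For every $\sigma>0$ there is $\tau>0$ such that, for large $N$, every $\tau$-rich set has at least $R^{3-\sigma}$ elements.*

*Proof.* If $\tau$-rich sets exist, write $R^{3-D(\tau)}$ for their least cardinality. Then $D(\tau)\le3$, and $D$ is also defined for all larger $\tau$. We claim that, for each fixed $\tau\le1/100$ and large $N$,
$$D(\tau)\le\tfrac23D(18\tau)+15\tau.\tag4$$

Let $B$ be a smallest $\tau$-rich set, and let $S'=S_N\cap(t+B)$ have at least $R^{1-\tau}$ elements. Put $P=R^{4\tau}$ and $\Delta=R^{D(18\tau)-D(\tau)}$.

Suppose that $w\in\mathbb Z^3$ and $0<|w|\le4P^2$. A residue class modulo $\ell$ contains at most $|w|+1$ of the integers $w\cdot v$ with $v\in S_N$. By Lemma 1, the image $w\cdot B\subset\mathbb F_\ell$ therefore satisfies
$$|w\cdot B|\ge R^{1-10\tau}.\tag5$$

Let $y$ be either quaternion from Lemma 2, let $g$ be its rotation, and let $u$ be twice its pure part. Since $\operatorname{nr}y<\ell$, the matrix $g$ acts on $G$ as an automorphism. The integer matrix $(\operatorname{nr}y)(g-I)$ has rank $2$, and its $2\times2$ minors have absolute value at most $8P^4<\ell$. Thus the kernel of $g-I$ on $G$ is the line $\mathbb F_\ell u$. Also $u\cdot(g-I)b=0$ for all $b\in G$.

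If $v,v',gv,gv'$ all lie in $S'$, then $v-v'\in2B\cap g^{-1}(2B)$. By Lemma 2 this intersection is $18\tau$-rich, and hence
$$|2B\cap g(2B)|\ge|B|/\Delta .$$
Every element of $2B+gB$ has at least $|2B\cap g(2B)|$ representations in $4B+g(3B)$. It follows that
$$|2B+gB|\le R^{5\tau}\Delta|B|.\tag6$$

The sets $b+(g-I)B$ with $b\in B$ lie in $2B+gB$, and they are disjoint for different values of $u\cdot b$. So (5) and (6) give
$$|(g-I)B|\le R^{15\tau-1}\Delta|B|.$$
Each fibre of $g-I$ on $B$ lies in a translate of $2B\cap\mathbb F_\ell u$. Consequently
$$|2B\cap\mathbb F_\ell u|\ge R^{1-15\tau}/\Delta.\tag7$$

Now use both axes $u_1,u_2$, and put $w=u_1\times u_2$. We have $0<|w|\le4P^2<\ell$, so $u_1$ and $u_2$ remain independent modulo $\ell$. By (7), at least $R^{2-30\tau}\Delta^{-2}$ elements of $4B$ are orthogonal to $w$. Adding elements $b\in B$ with distinct values of $w\cdot b$ and using (5), we get
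$$R^{4\tau}|B|\ge|5B|\ge R^{3-40\tau}\Delta^{-2}.$$
Thus $D(\tau)\le2\big(D(18\tau)-D(\tau)\big)+44\tau$, which implies (4).

If $18^J\tau\le1/100$, then $J$ applications of (4) give
$$D(\tau)\le3(2/3)^J+2\cdot12^J\tau.$$
This is at most $\sigma$ if we first choose $J$ large and then $\tau$ small. ∎

We also need the weighted Balog–Szemerédi–Gowers theorem of Bourgain and Gamburd, in the following form (see [T, §1.4]). There is an absolute constant $C$ with this property. Let $K\ge2$, and let $\nu$ be a symmetric probability measure on $G$ with $\|\nu*\nu\|_2\ge\|\nu\|_2/K$, the norms being taken with counting measure. Then there are a $K^C$-approximate group $B$ and a point $t\in G$ such that
$$|B|\le K^C\|\nu\|_2^{-2},\qquad\nu(t+B)\ge K^{-C}.\tag8$$

**Proof of Theorem 1.** (i) Take $\tau$ from Lemma 3 with $\sigma=\varepsilon/4$, and choose $\gamma>0$ with $C\gamma\le\min(\tau/2,\varepsilon/4)$. Let $\nu_0$ be the uniform probability measure on $S_N\subset G$, and put $\nu_{j+1}=\nu_j*\nu_j$. The numbers $\|\nu_j\|_2^2$ are nonincreasing and lie in $[R^{-4},1]$. Hence, with $J=\lceil4/\gamma\rceil$, some $j<J$ satisfies
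$$\|\nu_{j+1}\|_2\ge R^{-\gamma}\|\nu_j\|_2.$$

Apply (8) to $\nu_j$ with $K=R^\gamma$. Since $\nu_j$ is an average of translates of $\nu_0$, some translate of $B$ has $\nu_0$-measure at least $R^{-C\gamma}$. By (1), $B$ is $\tau$-rich. Lemma 3 now gives
$$\|\nu_J\|_2^2\le\|\nu_j\|_2^2\le R^{C\gamma}/|B|\le R^{-3+\varepsilon/2}.$$
Put $s=2^{J+1}$. An equation in $\mathbb Z^3$ implies the corresponding congruence modulo $\ell$, so
$$\int_{\mathbb T^3}|\widehat S_N(\alpha)|^s\,d\alpha\le|S_N|^s\|\nu_J\|_2^2\le|S_N|^sR^{-3+\varepsilon/2}.\tag9$$
The number of representations of $w$ is a Fourier coefficient of $\widehat S_N^{\,s}$, and (i) follows.

(ii) Apply Cauchy's inequality and (i) to each Fourier coefficient of $F^s$. This gives
$$\|F\|_{2s}^{2s}\le|S_N|^sR^{-3+\varepsilon}\|F\|_2^{2s}.$$
For $p>2s$, combine this with $\|F\|_\infty\le|S_N|^{1/2}\|F\|_2$.

(iii) As $s$ is even and $|a(v)|\le1$, the bound (9) also holds for $\int|F|^s$. Take a maximal $1/R$-separated set of points at which $|F|\ge R^{1-\delta}$, and let $Z$ be its size. Since $|\nabla F|\le R^{2+o(1)}$, we have $|F|\ge R^{1-\delta}/2$ on the disjoint balls of radius $R^{-1-2\delta}$ about these points. Therefore
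$$Z\le R^{\varepsilon/2+(s+6)\delta+o(1)}.$$
This is at most $R^\varepsilon$ when $\delta$ is small. ∎

## 3. Proofs of Theorems 2 and 3

The next lemma is a form of Eichler's commutation relation. For $M=1$ and $\alpha=0$ it is Hurwitz's formula [S, Lemma 3]. We put $S_M=\emptyset$ when $M$ is not an integer.

**Lemma 4.** *Let $M,k$ be positive integers with $k$ odd. Then*
$$\widehat S_{Mk^2}(\alpha)=\sum_{\substack{d,f\ge1\\ df\mid k}}\mu(df)\left(\frac{-M}d\right)\frac f{24}\sum_{\substack{x\in\mathcal O\\ \operatorname{nr}x=k/(df)}}\widehat S_{M/f^2}\big(df^2A_x^{\mathsf T}\alpha\big).\tag{10}$$

*Proof.* Consider formal linear combinations of points of $\mathbb Z^3$, and write $[M]$ for the sum of the points of $S_M$. Let $E_d$ send the point $v$ to the point $dv$. For odd $m$, let $T_m$ send $v$ to $1/24$ times the formal sum of the points $A_xv$ with $\operatorname{nr}x=m$.

The factorization of Hurwitz quaternions gives $T_mT_{m'}=T_{mm'}$ for coprime $m,m'$. For an odd prime $p$ and $j\ge1$ it gives
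$$T_pT_{p^j}=T_{p^{j+1}}+pE_{p^2}T_{p^{j-1}}.\tag{11}$$
We claim that
$$T_p[M]=[Mp^2]+Y,\qquad Y=\left(\frac{-M}p\right)E_p[M]+pE_{p^2}[M/p^2].\tag{12}$$

Identify $\mathcal O\otimes\mathbb Z_p$ with $M_2(\mathbb Z_p)$. The coefficient of $w\in S_{Mp^2}$ in $T_p[M]$ is the number of lattices $L\subset\mathbb Z_p^2$ of index $p$ with $wL\subset pL$.

If $p\nmid w$, then $L$ must be the kernel of $w$ modulo $p$. This kernel is $w\mathbb Z_p^2+p\mathbb Z_p^2$, and it satisfies the condition because $w^2=-Mp^2$. If $w=pv$, we are counting the lines modulo $p$ that are stable under $v$. There are $1+\left(\frac{-M}p\right)$ of these if $p\nmid v$, and $p+1$ if $p\mid v$. This proves (12).

Replacing $M$ by $Mp^{2j}$ in (12), we find that
$$T_p[Mp^{2j}]=[Mp^{2j+2}]+pE_{p^2}[Mp^{2j-2}]\qquad(j\ge1).$$
With (11), induction gives
$$[Mp^{2j}]=T_{p^j}[M]-T_{p^{j-1}}Y.$$
Apply this to each prime dividing $k$ and take Fourier transforms. ∎

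**Proof of Theorem 2.** We first treat the complete sum. We assume that $|\widehat S_N(\alpha)|\ge R^{1-\delta}$ and show that $\alpha\in\mathfrak M(\varepsilon)$.

Theorem 1(iii) has the following consequence.

$(*)$ For every $\sigma>0$ there is $\lambda(\sigma)\in(0,\sigma)$ with this property. If $M'$ is admissible, $R^{\eta/2}\le\sqrt{M'}\le R$ and $E\subset S_{M'}$, then the points $\theta$ with
$$\Big|\sum_{v\in E}e(\theta\cdot v)\Big|\ge\sqrt{M'}\,R^{-\lambda(\sigma)}$$
lie in at most $R^\sigma$ balls of radius $1/\sqrt{M'}$.

Put
$$\sigma_2=\min(\varepsilon,\eta)/10,\qquad\sigma_1=\lambda(\sigma_2)/4,\qquad\delta=\lambda(\sigma_1)/7.$$

*Step 1: many large values on a smaller sphere.* Since $4\nmid N$, the number $k$ in (2) is odd. Apply (10) with $M=N/k^2$. For odd $m$ there are $24\sum_{r\mid m}r$ elements of $\mathcal O$ of norm $m$. So the term indexed by $(d,f)$ has absolute value at most $R^{1+o(1)}/(df)$, and there are $R^{o(1)}$ terms. One of them has absolute value at least $R^{1-2\delta}$, and for this term $df\le R^{3\delta}$. Put
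$$N_1=M/f^2,\qquad R_1=\sqrt{N_1},\qquad k_1=k/(df),\qquad\alpha'=df^2\alpha.$$
Both $N_1$ and $k_1^2$ are admissible. Moreover $R_1,k_1\ge R^{\eta/2}$ and $R^{1-6\delta}\le R_1k_1\le R$, and
$$\sum_{\operatorname{nr}x=k_1}|\widehat S_{N_1}(A_x^{\mathsf T}\alpha')|\ge R^{1-5\delta}.$$
Hence at least $k_1R^{-7\delta}$ of these $x$ satisfy $|\widehat S_{N_1}(A_x^{\mathsf T}\alpha')|\ge R_1R^{-7\delta}$. By $(*)$, there is a set $X$ of at least $k_1R^{-2\sigma_1}$ of them for which $A_x^{\mathsf T}\alpha'$ lies in one ball of radius $1/R_1$.

*Step 2: many multiples of $\alpha'$ give large values.* Let $\mathbf i=(1,0,0)$ and
$$E=\{x\mathbf i\bar x:x\in X\}\subset S_{k_1^2}.$$
If $x,x'\in X$ have the same image, then $\bar xx'$ commutes with $\mathbf i$, so it is a Gaussian integer of norm $k_1^2$. Each fibre therefore has at most $R^{o(1)}$ elements, and $|E|\ge k_1R^{-3\sigma_1}$.

The first coordinate of $A_x^{\mathsf T}\alpha'$ is $\alpha'\cdot(x\mathbf i\bar x)$. Thus the numbers $\alpha'\cdot v$ with $v\in E$ are all within $1/R_1$ of one point of $\mathbb R/\mathbb Z$. With $H=\lfloor R_1/10\rfloor$, we obtain
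$$\Big|\sum_{v\in E}e(h\alpha'\cdot v)\Big|\ge|E|/2\ge k_1R^{-4\sigma_1}\qquad(1\le h\le H).$$
Put $\xi=R^{-\sigma_2}$. A second application of $(*)$ gives a set $\mathcal H\subset\{1,\ldots,H\}$ with $|\mathcal H|\ge\xi H$ and
$$\|(h-h')\alpha'\|\le2/k_1\qquad(h,h'\in\mathcal H).$$

*Step 3: the rational approximation.* Two elements of $\mathcal H$ differ by a positive integer $q\le2/\xi$. Put $b=\|q\alpha'\|\le2/k_1$, and suppose that $b>0$.

Some class modulo $q$ contains at least $\xi^2H/2$ elements of $\mathcal H$. So $jb$ is within $2/k_1$ of an integer for at least $\xi^2H/2$ integers $j\in[0,H]$. On the other hand, the number of such $j$ is at most
$$(Hb+2)\Big(\frac4{k_1b}+1\Big)\le\frac{6H}{k_1}+\frac{12}{k_1b}.$$
Since $k_1\ge24\xi^{-2}$, it follows that $b\le48/(\xi^2k_1H)$. This also holds if $b=0$. Therefore $q'=df^2q$ satisfies
$$q'\ll R^{\sigma_2+6\delta},\qquad\|q'\alpha\|\ll R^{2\sigma_2+6\delta-1}.$$
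Hence $\alpha\in\mathfrak M(\varepsilon)$, as required.

*Step 4: boxes.* We may suppose that $\mathcal B\subset[-R,R]^3$. The sum in the theorem equals
$$\int_{\mathbb T^3}\Phi(\beta)\widehat S_N(\alpha+\beta)\,d\beta,\qquad\Phi(\beta)=\sum_{v\in\mathcal B\cap\mathbb Z^3}e(-\beta\cdot v).$$
Here $\int|\Phi|\ll\log^3R$ and $\Phi(\beta)\ll R^2/\|\beta\|$.

Put $\sigma=\varepsilon/10$. On the set where $\alpha+\beta\notin\mathfrak M(\sigma)$, the result for complete sums saves a power of $R$. The remaining $\beta$ form a set of measure $O(R^{4\sigma-3})$. They satisfy $\|\beta\|\gg R^{\varepsilon-\sigma-1}$, because $\alpha\notin\mathfrak M(\varepsilon)$. Their contribution is thus at most $R^{1+5\sigma-\varepsilon+o(1)}$. The theorem follows with a smaller $\delta$. ∎

**Proof of Theorem 3.** The map $(x,y,z)\mapsto(2x+1,2y+1,2z+1)$ identifies $\mathcal T_n$ with the part of $S_N$ in the positive octant. So $|\mathcal T_n|=R^{1+o(1)}$. By Theorem 2, for each $\varepsilon>0$ there is $\delta>0$ such that
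$$\Big|\sum_{\mathbf x\in\mathcal T_n}e(\alpha\cdot\mathbf x)\Big|\le R^{1-\delta}\quad\text{if }\|q\alpha\|>2R^{\varepsilon-1}\text{ for all }1\le q\le R^\varepsilon.\tag{13}$$

(i) Take $\varepsilon=\eta/2$, and put $J_0=\lceil\eta m\rceil$ and $J=\lfloor(1-\eta)m\rfloor+1$. Expand the indicator of the digit conditions as
$$\sum_{h\in(\mathbb Z/2^J\mathbb Z)^3}\kappa(h)\,e(h\cdot\mathbf x/2^J),\qquad\kappa(0)=2^{-u}.$$

The lowest $J_0$ digits of each variable are free. Hence $\kappa(h)=0$ if $h\ne0$ and the denominator of $h/2^J$ divides $2^{J_0}$. For every other nonzero $h$ and every $1\le q\le R^\varepsilon$, the vector $qh/2^J$ is not integral, and so
$$\|qh/2^J\|\ge2^{-J}\gg R^{\eta-1}.$$
By (13), the required count is
$$2^{-u}|\mathcal T_n|+O\Big(R^{1-\delta}\sum_h|\kappa(h)|\Big).\tag{14}$$

We estimate the last sum in the usual way (compare [B2]). The free digits form at most $u+3$ runs, whose lengths $L_i$ add up to at most $3m$. The function $2^u|\kappa|$ is a product of normalized geometric sums, one for each run. For a run of length $L$,
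$$\sup_\theta\sum_{r\bmod2^L}2^{-L}\Big|\sum_{0\le a<2^L}e\big(a(\theta+r/2^L)\big)\Big|\le C_0L,$$
where $C_0$ is absolute.

In each coordinate, sum over the digits of $h$ block by block, beginning with the highest. A free run contributes at most $C_0L_i$, and a prescribed digit contributes $2$. Since $C_0L\le C_\delta2^{\delta L/12}$ for some $C_\delta\ge1$, we obtain
$$\sum_h|\kappa(h)|\le\prod_i(C_0L_i)\le C_\delta^{u+3}R^{\delta/4}.$$
If $c$ is small, then $(2C_\delta)^{u+3}\ll R^{\delta/4}$. The relative error in (14) is then at most $R^{-\delta/2+o(1)}$.

(ii) Take $\varepsilon=1/10$. Let $\alpha=(h_1\theta_1,h_2\theta_2,h_3\theta_3)$, where $h_i\in\mathbb Z$ and $0<\max|h_i|\le R^{1/10}$. Roth's theorem gives $\|q\alpha\|\gg R^{-2/5}$ for $1\le q\le R^{1/10}$, so (13) applies. By the Erdős–Turán–Koksma inequality, the discrepancy is $O(R^{-1/10}+R^{-\delta/2})$. ∎

## 4. A conjecture and further remarks

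**Conjecture.** *Theorem 2 holds for every sufficiently large admissible $N$, without the hypothesis (2).*

By Theorem 1(iii), the possible exceptions for a given $N$ lie in at most $R^\varepsilon$ balls of radius $1/R$, out of about $R^3$ needed to cover the torus. The square divisor serves to turn one exceptional frequency into many, through (10). For squarefree $N$ each rotation of Lemma 2 acts on only a small part of $S_N$, and we have found no substitute for (10).

Some major arcs must be excluded in Theorem 2. For $n=2t_m$ we have $4n+1=(2m+1)^2$, and Sun's signed count [S, Lemma 2] equals $(-1)^m(2m+1)$. Its absolute value is the radius of the sphere.

Theorem B is used only to obtain (3), and any fixed zero-free half-plane for real characters would serve equally well. If $N$ runs through a fixed square class, then all the spheres in our proofs lie in that class or have integral radius. In that case (3) follows from the prime number theorem in arithmetic progressions, and Theorems 1–3 do not depend on Theorem B.

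Our results concern large integers. They do not decide Conjecture 3 of [S], which asks for exact lists of exceptions.
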